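\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm}
\usepackage{geometry}

\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ind}{\mathbbm{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}

\title[Entry times without decay of correlations]{Compound Poisson entry times for arbitrary null sets without decay of correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, under a weak boundary condition, the entry times to shrinking neighbourhoods of a null set have only compound Poisson limits whenever the measure is ergodic and has a product structure on some set of positive measure. No mixing is assumed. The result applies to every ergodic hyperbolic SRB measure $\mu$ of a $C^{1+\alpha}$ diffeomorphism and to every set whose $\rho$-neighbourhood has measure $o(1/|\log\rho|)$. It holds along all radii if $\dim\mu>\dim M-1$, and outside a set of radii of density zero otherwise. Both thresholds are sharp. We also prove that for every such measure the visits to balls around almost every point are Poissonian in the limit, along all radii. The cluster sizes are determined by return probabilities, and an example shows that these cannot in general be computed from time windows of fixed length.
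\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Poisson law for the number of visits to a small set goes back, for Axiom A systems, to Pitskel~\cite{Pit91} and Hirata~\cite{Hir93}. Some restriction on the sets is necessary, since general sets produce essentially arbitrary limits~\cite{Lac02}. For metric balls in nonuniformly hyperbolic systems, Chazottes and Collet~\cite{CC13} proved the Poisson law for Young towers with exponential tails and one-dimensional unstable manifolds. Polynomial tails were treated by Haydn and Wasilewska~\cite{HW16}, by P\`ene and Saussol~\cite{PS16}, and by Bunimovich and Su~\cite{BS22}. In~\cite{PS16} thin annuli are assumed to have small measure, and the verification of this for higher dimensional systems or polynomial towers is left open. Pawelec, Urba\'nski and Zdunik~\cite{PUZ} obtained such an estimate for most radii, and for all radii in conformal systems. Results without a mixing rate were proved by Bruin and Todd~\cite{BT09} for interval maps, and by Zweim\"uller~\cite{Zwe22} under a compactness condition on forward images of the target sets.

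Haydn and Vaienti~\cite{HV} replaced the centre of the ball by an arbitrary null set $\Gamma$. Their main theorem asserts a compound Poisson limit for the visits to $B_\rho(\Gamma)$. It assumes sufficiently fast polynomial decay of correlations, together with conditions on distortion, dimensions and annuli. Yang~\cite{Yan21} obtained versions for Young towers, which in the invertible case require correlations of order $o(1/n)$. There are further versions for $\phi$-mixing measures~\cite{GHV} and for random systems~\cite{AHV,AFGV}. All of these use a quantitative mixing property of the map or of an induced map.

Here we remove the mixing hypothesis. Theorem~\ref{thm.main} shows that ergodicity, a product structure on one set of positive measure, and a weak boundary condition force every limit of the entry process to be compound Poisson. It also gives a necessary and sufficient condition for convergence. No Markov structure or tower is needed, so the theorem applies to all ergodic hyperbolic SRB measures. For these, Theorem~\ref{thm.srb} gives the optimal condition on the size of $B_\rho(\Gamma)$, and Theorem~\ref{thm.points} gives the Poisson law at almost every point with no further hypothesis. To our knowledge the latter was not known in this generality even for volume preserving surface diffeomorphisms.

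In~\cite{HV} the parameters are computed from the returns in a window of fixed length $K$, letting first $\rho\to0$ and then $K\to\infty$. We use windows of length $\eps/\mu(B_\rho(\Gamma))$ instead, and Theorem~\ref{thm.windows} gives conditions under which they can be shortened. Some change is unavoidable: we give a set $\Gamma$ which, for a toral automorphism, satisfies the hypotheses of \cite[Theorem~1]{HV} but not its conclusion. Our method gives no error terms.

The proof is a variant of the Hopf argument; see~\cite{CHT} for its use in proving multiple mixing. Future visits depend essentially only on the stable leaf, and past visits only on the unstable leaf, so the two are independent for a product measure. By a principle due to Eagleson~\cite{Eag76}, developed for hitting times by Zweim\"uller~\cite{Zwe07,Zwe22}, an absolutely continuous change of measure does not affect the limit. The passage from asymptotic independence to compound Poisson limits is due to Hsing, H\"usler and Leadbetter~\cite{HHL88}. For stationary sequences, the link between non-singularity of past and future and the weak Bernoulli property goes back to Berbee~\cite{Ber79}. Our treatment of short returns at typical points follows the strategy of~\cite{PS16}.

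Section~\ref{sec.cp} recalls the compound Poisson distribution and Section~\ref{sec.results} states the results. Section~\ref{sec.return} relates entry and return times. Section~\ref{sec.indep} establishes asymptotic independence, from which Theorem~\ref{thm.main} follows in Section~\ref{sec.proof}. Section~\ref{sec.short} deals with short returns and Section~\ref{sec.srb} with SRB measures. The examples are in Section~\ref{sec.examples}.

\section{Compound Poisson Distribution}\label{sec.cp}

Let $c_1,c_2,\dots\ge0$ have finite sum. The \emph{compound Poisson process with rates $c_\ell$} is $X_t=\sum_\ell\ell N^\ell_t$, where the $N^\ell$ are independent Poisson processes with intensities $c_\ell$. Thus $c_\ell$ is the rate of clusters of size $\ell$, and
$$
\EE\, z^{X_t}=\exp\Bigl(t\sum_{\ell\ge1}c_\ell(z^\ell-1)\Bigr).
$$
We allow all rates to vanish. In every other case $X_t$ is unbounded for $t>0$.

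Every infinitely divisible law on $\mathbb{N}_0$ is compound Poisson \cite[XII.2]{Fel}. Consequently, if $\nu_t$, $t>0$, are probability measures on $\mathbb{N}_0$ with $\nu_{t+t'}=\nu_t*\nu_{t'}$, then there are unique rates for which $\nu_t$ is the law of $X_t$ for all $t$.

Put $\Phi_\ell(t)=\EE\min(X_t,\ell)$. Each $\PP(X_t=k)$ is an exponential in $t$ times a polynomial. Hence $\Phi_\ell$ is smooth on $[0,\infty)$, and
\begin{equation}\label{eq.Phi}
\Phi_\ell'(0)=\sum_{j\ge1}c_j\min(j,\ell).
\end{equation}

\section{Assumptions and main results}\label{sec.results}

\subsection{The counting function}
Let $M$ be a complete separable metric space, $T:M\to M$ a Borel map and $\mu$ an invariant Borel probability measure. For a nonempty set $\Gamma\subset M$ write
$$
U=B_\rho(\Gamma)=\{y:\dist(y,\Gamma)<\rho\},\qquad m=m(\rho)=\mu(U),
$$
$$
A_{\rho,r}=\{y:|\dist(y,\Gamma)-\rho|\le r\}.
$$
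We always assume that $0<m(\rho)\to0$ as $\rho\to0$. Limits in $\rho$ are taken along a set $\cS\subset(0,1)$ of radii which accumulates at $0$. We study
$$
\xi^t_U=\sum_{n=0}^{\lfloor t/\mu(U)\rfloor}\ind_U\circ T^n,\qquad t>0,
$$
as a process on $(M,\mu)$. Convergence means convergence of the finite dimensional distributions.

Let $\tau_U^\ell$ be the time $n\ge1$ of the $\ell$th entry to $U$, with $\tau_U=\tau_U^1$ and $\tau^0_U=0$. With $\mu_U$ the conditional measure on $U$, put
$$
\hat\alpha_\ell(L,U)=\mu_U(\tau_U^{\ell-1}\le L).
$$
The parameters of~\cite{HV} are, when the limits exist,
\begin{equation}\label{eq.fixed}
\hat\alpha_\ell=\lim_{K\to\infty}\lim_{\rho\to0}\hat\alpha_\ell(K,U),\qquad\alpha_\ell=\hat\alpha_\ell-\hat\alpha_{\ell+1}.
\end{equation}
We say that $\hat\alpha^*_\ell$ \emph{exists} if the following two numbers agree:
\begin{equation}\label{eq.kac}
\hat\alpha^*_\ell=\lim_{\eps\to0}\liminf_{\rho\to0}\hat\alpha_\ell(\eps/m,U)=\lim_{\eps\to0}\limsup_{\rho\to0}\hat\alpha_\ell(\eps/m,U).
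\end{equation}
We then put $\alpha^*_\ell=\hat\alpha^*_\ell-\hat\alpha^*_{\ell+1}$. The notation $a\lesssim b$ means that $a\le Cb$ for a constant $C$.

\subsection{The hyperbolic structure}
Let $(\Omega,\sigma,\PP)$ be the natural extension. Its points are the orbits $x=(x_n)_{n\in\mathbb{Z}}$, the map $\sigma$ is the shift, and $x_0$ has law $\mu$. For invertible $T$ we identify $\Omega$ with $M$.

A \emph{rectangle} is a Borel set $R\subset\Omega$ with $\PP(R)>0$, together with Borel maps $\gamma^s,\gamma^u$ from $R$ to standard Borel spaces and a non-increasing function $\delta:[0,\infty)\to[0,\infty]$ tending to $0$, such that for $x,y\in R$ and $n\ge0$
\begin{align*}
\gamma^s(x)=\gamma^s(y)&\quad\Longrightarrow\quad\dist(x_n,y_n)\le\delta(n),\\
\gamma^u(x)=\gamma^u(y)&\quad\Longrightarrow\quad\dist(x_{-n},y_{-n})\le\delta(n).
\end{align*}
One should think of $\gamma^s(x)$ and $\gamma^u(x)$ as the stable and unstable leaves through $x$. Their laws under $\PP_R=\PP(\cdot\mid R)$ are denoted by $\upsilon^s$ and $\upsilon^u$.

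\subsection{Assumptions}
We make three assumptions.

\smallskip
\noindent(I) \emph{Ergodicity:} The measure $\mu$ is ergodic.

\smallskip
\noindent(II) \emph{Product structure:} There is a rectangle for which the law of $(\gamma^s,\gamma^u)$ under $\PP_R$ has a density $h$ with respect to $\upsilon^s\times\upsilon^u$.

\smallskip
\noindent(III) \emph{Boundary:} For every $\eps>0$, the annulus $A=A_{\rho,\delta(\eps/m)}$ satisfies $\mu(\tau_A\le1/m)\to0$ as $\rho\to0$.

\smallskip
For (II) it suffices to have a density with respect to some product of finite measures, because such a density vanishes almost everywhere on the set where one of its marginal densities does. For (III) it suffices that $\mu(A)=o(m)$.

\begin{thrm}\label{thm.main}
Assume {\rm(I)--(III)}.

{\rm(a)} Every sequence of radii in $\cS$ tending to $0$ has a subsequence along which $(\xi^t_U)_{t>0}$ converges to a compound Poisson process. Its rates satisfy $\sum_\ell\ell c_\ell\le1$.

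{\rm(b)} The process converges as $\rho\to0$ in $\cS$ if and only if $\hat\alpha^*_\ell$ exists for every $\ell$. In that case
$$
c_\ell=\alpha^*_\ell-\alpha^*_{\ell+1}.
$$
\end{thrm}

\begin{remark}\label{rem.HV}
Suppose, as in~\cite{HV}, that $\delta(n)\lesssim n^{-\kappa}$, that $m\lesssim\rho^{d_0}$, and that $\mu(A_{\rho,r})\lesssim r^\eta\rho^{-\beta}m$ for $r<\rho$. Then (III) holds as soon as
\begin{equation}\label{eq.exponents}
\kappa d_0>\max(1,\beta/\eta).
\end{equation}
In~\cite{HV} one needs $d_0>\beta/(\kappa\eta-1)$, as well as decay of correlations, a lower bound on $m$, and bounds on images, distortion and unstable dimension. On the other hand, \cite{HV} does not assume absolutely continuous holonomies and allows the distortion to grow, so (II) is not a formal consequence of the hypotheses made there.
\end{remark}

For an ergodic measure of a diffeomorphism, let $\dim\mu$ be the almost sure value of $\liminf_{r\to0}\log\mu(B_r(y))/\log r$. A measure is \emph{hyperbolic} if it has no zero Lyapunov exponent. It is \emph{SRB} if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds.

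\begin{thrm}\label{thm.srb}
Let $T$ be a $C^{1+\alpha}$ diffeomorphism of a compact Riemannian manifold of dimension $D$, and let $\mu$ be an ergodic hyperbolic SRB measure. Let $\Gamma$ be any set with
\begin{equation}\label{eq.log}
0<\mu(B_\rho(\Gamma))=o(1/|\log\rho|).
\end{equation}

{\rm(a)} If $\dim\mu>D-1$, then the conclusions of Theorem~\ref{thm.main} hold with $\cS=(0,1)$.

{\rm(b)} In general they hold with $\cS=(0,1)\setminus\mathcal{E}$, where $\Leb(\mathcal{E}\cap(0,s))=O(s^2)$.

\noindent Both statements are false if $o$ is replaced by $O$ in~\eqref{eq.log}, and {\rm(a)} is false if $\dim\mu=D-1$ is allowed.
\end{thrm}

Part (a) covers all absolutely continuous ergodic hyperbolic measures. It also covers all ergodic hyperbolic SRB measures on surfaces, where $\dim\mu>1$ by Young's formula~\cite{You82} and the entropy formula.

\begin{thrm}\label{thm.points}
Let $T$ and $\mu$ be as in Theorem~\ref{thm.srb}. For $\mu$-almost every $z$, the process $(\xi^t_{B_\rho(z)})_{t>0}$ converges as $\rho\to0$ to the Poisson process of intensity one. Moreover, under $\mu_{B_\rho(z)}$ the number of returns $\xi^t_{B_\rho(z)}-1$ converges to the Poisson law with mean $t$.
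\end{thrm}

To shorten the windows in~\eqref{eq.kac} we need some uniformity near $\Gamma$. For $H\in\mathbb{N}$ let $R_H=\{x\in R:h(\gamma^s(x),\gamma^u(x))\le H\}$ and
$$
\cG_H=\bigl\{x:\ \#\{i\in[n,2n):\sigma^ix\in R_H\}\ge n/H\ \text{ for all integers }n\ge H\bigr\}.
$$
These sets increase with $H$, and $\PP(\cG_H)\to1$ by the ergodic theorem.

\smallskip
\noindent(IV) \emph{Tightness:} $\lim_{H\to\infty}\limsup_{\rho\to0}\PP(\cG_H^c\mid x_0\in U)=0$.

\smallskip
\noindent(V) \emph{Size on unstable leaves:} For each $H$ there is a constant $C_H$ such that $\PP_R(x\in R_H,\ x_n\in U\mid\gamma^u)\le C_Hm$ almost surely, for all $n\ge0$ and $\rho\in\cS$.

\smallskip
Assumption (IV) is automatic if $\PP(R)=1$ and $h$ is bounded. Assumption (V) is automatic if $\gamma^s(x)=x_0$, which is the case of expanding maps. It is similar to \cite[Assumption~4]{Yan21}.

\begin{thrm}\label{thm.windows}
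Assume {\rm(I), (II)} and {\rm(IV)}, and suppose that there are integers $J=J(\rho)\to\infty$ with
\begin{equation}\label{eq.J}
J\,m(2\rho)\to0,\qquad\mu(A_{\rho,\delta(J)})=o(m(\rho)).
\end{equation}
Then {\rm(III)} holds, and:

{\rm(a)} $\hat\alpha^*_\ell=\lim_{\rho\to0}\hat\alpha_\ell(3J,U)$ whenever either side exists.

{\rm(b)} If also {\rm(V)} holds, $\sum_nm(3\delta(n))<\infty$, and the limits~\eqref{eq.fixed} exist, then $\hat\alpha^*_\ell=\hat\alpha_\ell$. Hence $(\xi^t_U)$ converges to the compound Poisson process with rates $\alpha_\ell-\alpha_{\ell+1}$.
\end{thrm}

By Corollary~\ref{cor.lambda} below, the limit in (b) is the one stated in \cite[Theorem~1]{HV}. In the situation of Remark~\ref{rem.HV}, inequality~\eqref{eq.exponents} gives the summability in (b). It also gives~\eqref{eq.J}, with $J=\lceil\rho^{-v}\rceil$ and $\max(1,\beta/\eta)/\kappa<v<d_0$.

\section{Return times}\label{sec.return}

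In this section only the invariance of $\mu$ is used. Put $W_n=\sum_{i=0}^{n-1}\ind_U\circ T^i$. The next identity belongs to a well known family, see \cite{Roo88,HLV05,AFF20}.

\begin{lem}\label{lem.identity}
For $n\ge1$ and $\ell\ge0$,
$$
\EE\min(W_n,\ell)=m\sum_{j=0}^{n-1}\bigl(1-\hat\alpha_{\ell+1}(j,U)\bigr).
$$
\end{lem}

\begin{proof}
Since $W_{j+1}=\ind_U+W_j\circ T$, the difference $\min(W_{j+1},\ell)-\min(W_j,\ell)\circ T$ is the indicator function of $U\cap\{W_{j+1}\le\ell\}=U\cap\{\tau_U^\ell>j\}$. Integrate and sum over $j$.
\end{proof}

As a consequence, \cite[Theorem~2]{HV} holds without its condition $\sum_\ell\ell\hat\alpha_\ell<\infty$.

\begin{cor}\label{cor.lambda}
If the limits~\eqref{eq.fixed} exist and $\alpha_1>0$, then
$$
\lambda_\ell:=\lim_{n\to\infty}\lim_{\rho\to0}\mu(W_n=\ell\mid W_n\ge1)=\frac{\alpha_\ell-\alpha_{\ell+1}}{\alpha_1}.
$$
\end{cor}

\begin{proof}
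Subtracting the identities for $\ell$ and $\ell-1$ gives
$$
\frac{\mu(W_n\ge\ell)}{nm}=\frac1n\sum_{j<n}\bigl(\hat\alpha_\ell(j,U)-\hat\alpha_{\ell+1}(j,U)\bigr).
$$
This tends to $\alpha_\ell$ when $\rho\to0$ and then $n\to\infty$.
\end{proof}

\begin{lem}\label{lem.slope}
Suppose that along some set of radii $(\xi^t_U)$ converges to a compound Poisson process. Then along these radii, for all $t>0$ and $\ell\ge0$,
$$
1-\hat\alpha_{\ell+1}(t/m,U)\longrightarrow\Phi_\ell'(t).
$$
\end{lem}

\begin{proof}
By Lemma~\ref{lem.identity},
$$
\int_0^t\bigl(1-\hat\alpha_{\ell+1}(s/m,U)\bigr)\,ds=\EE\min(\xi^t_U,\ell)+O(m)\longrightarrow\Phi_\ell(t).
$$
The integrand is non-increasing in $s$. Its value at $t$ therefore lies between its averages over $[t,t+\eps]$ and $[t-\eps,t]$. Let $\rho\to0$ and then $\eps\to0$.
\end{proof}

\section{Asymptotic independence}\label{sec.indep}

Call a sequence of measurable functions $f_k:\Omega\to[0,1]$ \emph{asymptotically invariant} if $\EE|f_k\circ\sigma-f_k|\to0$. We recall the proof of Eagleson's principle \cite{Eag76,Zwe07}.

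\begin{lem}\label{lem.eagleson}
If {\rm(I)} holds and $(f_k)$ is asymptotically invariant, then $\EE(wf_k)-\EE(w)\EE(f_k)\to0$ for every $w\in L^1(\PP)$.
\end{lem}

\begin{proof}
This is clear for constant $w$. If $w=v\circ\sigma-v$ with $v$ bounded, then $\EE(w)=0$ and $\EE(wf_k)=\EE\bigl((v\circ\sigma)(f_k-f_k\circ\sigma)\bigr)\to0$. By ergodicity these functions span a dense subspace of $L^1(\PP)$. The claim follows since the $f_k$ are uniformly bounded.
\end{proof}

\begin{prop}\label{prop.hopf}
Assume {\rm(I)} and {\rm(II)}. Let $(f_k)$ and $(g_k)$ be asymptotically invariant, and write $\EE_R(f_k\mid\gamma^s)=\tilde f_k(\gamma^s)$ and $\EE_R(g_k\mid\gamma^u)=\tilde g_k(\gamma^u)$. If
\begin{equation}\label{eq.leaf}
\EE_R|f_k-\tilde f_k(\gamma^s)|\to0\qquad\text{and}\qquad\EE_R|g_k-\tilde g_k(\gamma^u)|\to0,
\end{equation}
then $\EE(f_kg_k)-\EE(f_k)\EE(g_k)\to0$.
\end{prop}

\begin{proof}
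For bounded $\psi$, Lemma~\ref{lem.eagleson} with $w=\ind_R\,\psi(\gamma^s)/\PP(R)$ gives
$$
\int\psi\tilde f_k\,d\upsilon^s-\EE(f_k)\int\psi\,d\upsilon^s\to0.
$$
The same holds for $\tilde g_k$ and $\upsilon^u$. Multiplying the two relations, we find that
$$
\iint\Psi(a,b)\bigl(\tilde f_k(a)\tilde g_k(b)-\EE(f_k)\EE(g_k)\bigr)\,d\upsilon^s(a)\,d\upsilon^u(b)\to0
$$
whenever $\Psi(a,b)=\psi(a)\psi'(b)$ with bounded factors. By linearity and density this extends to every $\Psi\in L^1(\upsilon^s\times\upsilon^u)$. Taking $\Psi=h$ and using~\eqref{eq.leaf}, we get
$$
\EE_R(f_kg_k)-\EE(f_k)\EE(g_k)\to0.
$$
The products $f_kg_k$ are asymptotically invariant too. So Lemma~\ref{lem.eagleson} with $w=\ind_R/\PP(R)$ gives $\EE_R(f_kg_k)-\EE(f_kg_k)\to0$, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

\subsection{Independence of the increments}
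Fix $0=t_0<t_1<\dots<t_q=t$. Put $n_i=\lfloor t_i/m\rfloor$ and $Y_i=\sum_{n_{i-1}<n\le n_i}\ind_U(x_n)$. We claim that for all $z_1,\dots,z_q\in(0,1]$
\begin{equation}\label{eq.indep}
\EE\prod_{i=1}^qz_i^{Y_i}-\prod_{i=1}^q\EE\, z_i^{Y_i}\longrightarrow0\qquad(\rho\to0).
\end{equation}
By induction on $q$ it suffices to apply Proposition~\ref{prop.hopf}, along an arbitrary sequence of radii, to
$$
f=z_q^{Y_q}\circ\sigma^{-n_{q-1}},\qquad g=\Bigl(\prod_{i<q}z_i^{Y_i}\Bigr)\circ\sigma^{-n_{q-1}}.
$$
We have $f\circ\sigma=f$ unless $x_n\in U$ for one of two values of $n$. Likewise $g\circ\sigma=g$ unless $x_n\in U$ for one of $q$ values of $n$. As $m\to0$, both functions are asymptotically invariant.

It remains to check~\eqref{eq.leaf}. Let $x$ and $y$ both have law $\PP_R$, have the same value of $\gamma^s$, and be conditionally independent given this value. By Jensen's inequality,
$$
\EE_R|f-\tilde f(\gamma^s)|\le\EE|f(x)-f(y)|.
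$$
If $f(x)\ne f(y)$, then $\ind_U(x_n)\ne\ind_U(y_n)$ for some $1\le n\le t/m$. Fix $\eps>0$. If $n\le\eps/m$, we use only that $x_n$ or $y_n$ lies in $U$. If $n>\eps/m$, then $\dist(x_n,y_n)\le\delta(\eps/m)$, and so $x_n\in A=A_{\rho,\delta(\eps/m)}$. Hence
$$
\EE|f(x)-f(y)|\le\frac{2\eps+\mu(\tau_A\le t/m)}{\PP(R)}.
$$
The interval $[1,t/m]$ is covered by boundedly many intervals of length $\lfloor1/m\rfloor$. By (III) and invariance, therefore, $\mu(\tau_A\le t/m)\to0$. Since $\eps$ is arbitrary, the first half of~\eqref{eq.leaf} follows.

The function $g$ depends only on $\ind_U(x_n)$ for $-t/m\le n\le0$. The same argument, with $\gamma^u$ and negative times, gives the second half. This proves~\eqref{eq.indep}.

\subsection{Convergence to a compound Poisson process}
We have $\EE\,\xi^t_U\le t+m$, so the laws are tight. From any sequence of radii we can extract a subsequence along which $\xi^t_U$ converges in law for all rational $t$. Since
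$$
\mu(\xi^t_U\ne\xi^{t'}_U)\le|t-t'|+m,
$$
it then converges for every $t>0$, to a law $\nu_t$ on $\mathbb{N}_0$ with mean at most $t$.

By stationarity, the law of $Y_i$ is within $O(m)$ of that of $\xi_U^{t_i-t_{i-1}}$ in total variation. Also $\xi_U^{t_i}=Y_1+\dots+Y_i$ outside a set of measure $m$. So~\eqref{eq.indep} shows that the increments converge jointly to independent variables with laws $\nu_{t_i-t_{i-1}}$. In particular $\nu_{t+t'}=\nu_t*\nu_{t'}$. By Section~\ref{sec.cp} the limit is a compound Poisson process, and the bound on the mean gives $\sum_\ell\ell c_\ell\le1$. This proves (a).

\subsection{The parameters}
If the process converges along $\cS$, then Lemma~\ref{lem.slope} and~\eqref{eq.Phi} show that every $\hat\alpha^*_{\ell+1}$ exists, and
\begin{equation}\label{eq.param}
1-\hat\alpha^*_{\ell+1}=\sum_jc_j\min(j,\ell),\qquad\ell\ge0.
\end{equation}
Taking differences gives $\alpha^*_\ell=\sum_{j\ge\ell}c_j$, and so $c_\ell=\alpha^*_\ell-\alpha^*_{\ell+1}$.

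Conversely, suppose that all $\hat\alpha^*_\ell$ exist. By the same lemma, the rates of every subsequential limit satisfy~\eqref{eq.param}. Thus there is only one such limit, and by (a) the process converges to it. \qed

\section{Short returns}\label{sec.short}

\subsection{A correlation bound}
For $E\subset M$ write $E^r=\{y:\dist(y,E)\le r\}$.

\begin{lem}\label{lem.corr}
Assume {\rm(II)}. For every $H$ there is a constant $C_H'$ such that, for all Borel sets $E,F\subset M$ and all $j\ge3H$,
$$
\PP(x\in\cG_H,\ x_0\in E,\ x_j\in F)\le C_H'\,\mu(E^{\delta(n)})\,\mu(F^{\delta(n)}),\qquad n=\lfloor j/3\rfloor.
$$
If {\rm(V)} holds and $F=U$, the last factor can be replaced by $m$.
\end{lem}

\begin{proof}
We have $\ind_{\cG_H}\le\frac Hn\sum_{i=n}^{2n-1}\ind_{R_H}\circ\sigma^i$. By invariance, it is therefore enough to bound
$$
P=\PP_R(x\in R_H,\ x_{-i}\in E,\ x_{j-i}\in F)
$$
for $n\le i<2n$. Note that $j-i\ge n$.

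Let $E'$ be the set of values $\gamma$ for which $\PP_R(x_{-i}\in E\mid\gamma^u=\gamma)>0$. Almost every $x\in R$ with $x_{-i}\in E$ has $\gamma^u(x)\in E'$. Conversely, for almost every $x$ with $\gamma^u(x)\in E'$ there is $y\in R$ with $\gamma^u(y)=\gamma^u(x)$ and $y_{-i}\in E$, and then $x_{-i}\in E^{\delta(n)}$. Hence
$$
\upsilon^u(E')\le\mu(E^{\delta(n)})/\PP(R).
$$
In the same way we obtain a set $F'$ of values of $\gamma^s$ with $\upsilon^s(F')\le\mu(F^{\delta(n)})/\PP(R)$. Since $h\le H$ on $R_H$, we get $P\le H\upsilon^u(E')\upsilon^s(F')$. Under (V), conditioning on $\gamma^u$ gives instead $P\le C_Hm\,\upsilon^u(E')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.windows}}
Fix $\eps>0$. For small $\rho$ we have $3J\le\eps/m$, so~\eqref{eq.J} implies (III). Put $e_H(\rho)=\PP(\cG_H^c\mid x_0\in U)$.

For $j>3J$ and small $\rho$, the set $U^{\delta(\lfloor j/3\rfloor)}\subset U\cup A_{\rho,\delta(J)}$ has measure at most $2m$. Summing the bound of Lemma~\ref{lem.corr} over $3J<j\le\eps/m$ gives
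$$
0\le\hat\alpha_\ell(\eps/m,U)-\hat\alpha_\ell(3J,U)\le e_H(\rho)+4C_H'\eps.
$$
Let $\rho\to0$, then $\eps\to0$, then $H\to\infty$. By (IV) this proves (a).

For (b), note that $U^r\subset B_{2\rho}(\Gamma)$ if $r<\rho$, and $U^r\subset B_{3r}(\Gamma)$ otherwise. For $K\ge3H$ and small $\rho$, the second form of Lemma~\ref{lem.corr}, summed over $K<j\le3J$, gives
$$
0\le\hat\alpha_\ell(3J,U)-\hat\alpha_\ell(K,U)\le e_H(\rho)+3C_H'\Bigl(J\,m(2\rho)+\sum_{n\ge\lfloor K/3\rfloor}m(3\delta(n))\Bigr).
$$
Let $\rho\to0$, then $K\to\infty$, then $H\to\infty$, and apply (a) and Theorem~\ref{thm.main}. \qed

\subsection{Typical points}
We use the Lebesgue differentiation theorem, which holds for every finite Borel measure on a compact Riemannian manifold \cite[2.8--2.9]{Fed}. The following proposition should be compared with the main theorem of~\cite{PS16}, which requires a tower with polynomial tails. Here $T$ need only be a Borel map.

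\begin{prop}\label{prop.points}
Let $M$ be a compact Riemannian manifold, and assume {\rm(I)} and {\rm(II)} with $\delta(n)\lesssim n^{-\kappa}$. Let $d>1/\kappa$ be such that $\limsup_{r\to0}r^{-d}\mu(B_r(y))<\infty$ almost everywhere. Then for almost every $z$ the following holds with $\Gamma=\{z\}$. If $s<\kappa d$ and $\mu(A_{\rho,\rho^s})=o(m)$ along $\cS$, then $(\xi^t_U)$ converges along $\cS$ to the Poisson process of intensity one.
\end{prop}

\begin{proof}
The functions $\psi_H(y)=\PP(\cG_H^c\mid x_0=y)$ decrease to $0$ almost everywhere. For almost every $z$ and all $H$, the average of $\psi_H$ over $B_\rho(z)$ tends to $\psi_H(z)$. So (IV) holds at almost every $z$.

Next we show that for each $d'\in(1/\kappa,d)$
\begin{equation}\label{eq.rec}
\omega(y):=\inf_{j\ge1}j^{1/d'}\dist(y,T^jy)>0\qquad\text{almost everywhere.}
\end{equation}
Let $E$ be a Borel set such that $\mu(B_r(y))\le Cr^d$ for all $y\in E$ and $r>0$. Countably many such sets exhaust $\mu$. Put $r=j^{-1/d'}$, with $j\ge3H$ so large that $\delta(\lfloor j/3\rfloor)\le r$. Let $\{y_i\}$ be a maximal $r$-separated subset of $E$. The balls $B_r(y_i)$ cover $E$, and the balls $B_{3r}(y_i)$ have bounded overlap. Applying Lemma~\ref{lem.corr} to $B_r(y_i)$ and $B_{2r}(y_i)$, we get
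$$
\PP\bigl(x\in\cG_H,\ x_0\in E,\ \dist(x_0,x_j)\le r\bigr)\le C_H'\sum_i\mu(B_{3r}(y_i))\,\mu(B_{4r}(y_i))\lesssim j^{-d/d'}.
$$
This is summable. By the Borel--Cantelli lemma, and since $H$ and $E$ are arbitrary, almost every $y$ satisfies $\dist(y,T^jy)>j^{-1/d'}$ for all large $j$. Such a point is not periodic, and~\eqref{eq.rec} follows.

Almost every $z$ is, for each rational $d'\in(1/\kappa,d)$, a density point of one of the sets $\{\omega>1/i\}$, $i\in\mathbb{N}$. Fix such a $z$ at which (IV) holds and $m(\rho)\lesssim\rho^d$. Choose $v$ and a rational $d'$ with $\max(1,s)/\kappa<v<d'<d$. Then $J=\lceil\rho^{-v}\rceil$ satisfies~\eqref{eq.J}.

If $y\in U$ and $\tau_U(y)\le3J$, then $\omega(y)\le2\rho(3J)^{1/d'}$, and this bound tends to $0$. As $z$ is a density point, $\hat\alpha_2(3J,U)\to0$. Theorem~\ref{thm.windows}(a) gives $\hat\alpha^*_\ell=0$ for all $\ell\ge2$. By Theorem~\ref{thm.main} the process converges, with $c_1=1$ and $c_\ell=0$ for $\ell\ge2$.
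\end{proof}

\section{Hyperbolic SRB measures}\label{sec.srb}

In this section $T$ and $\mu$ are as in Theorem~\ref{thm.srb}.

\subsection{The product structure}\label{sec.pesin}
We use the following standard facts from Pesin theory: the stable manifold theorem, the absolute continuity theorem and the SRB property; see~\cite{BP07}. After decreasing $\alpha\le1$ if necessary, $M$ is up to a null set a countable union of compact sets $R$ of positive measure, obtained by cutting Pesin blocks into small pieces, with these properties.

\begin{itemize}
\item[(P1)] Through each $x\in R$ pass a stable disc $W^s(x)$ and an unstable disc $W^u(x)$, which depend continuously on $x$. Two discs of the same kind are equal or disjoint. Two discs of different kinds meet transversally in exactly one point.
\item[(P2)] There are $C,\chi>0$ such that $T^n$ maps each stable disc, and $T^{-n}$ each unstable disc, to a set of diameter at most $Ce^{-\chi n}$.
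\item[(P3)] In normal coordinates at a point $x_*\in R$, the unstable discs are graphs $\phi_\gamma(v)=(v,g_\gamma(v))$ over a common cube $Q\subset\mathbb{R}^u$, $u\ge1$. The derivatives $Dg_\gamma$ are uniformly $\alpha$-H\"older. The coordinate neighbourhood and $\sup_\gamma\|Dg_\gamma\|$ can be taken as small as we wish.
\item[(P4)] The holonomies along the stable discs, between any two unstable discs, are absolutely continuous.
\item[(P5)] The conditional measures of $\mu|_R$ on the unstable discs are absolutely continuous with respect to leaf volume.
\end{itemize}

Fix one such $R$ and put $\gamma^s(x)=W^s(x)\cap W^u(x_*)$ and $\gamma^u(x)=W^u(x)\cap W^s(x_*)$. By (P1) and (P2) this is a rectangle with $\delta(n)=Ce^{-\chi n}$. By (P4) and (P5), the conditional law of $\gamma^s$ given $\gamma^u$ is almost surely absolutely continuous with respect to the volume on $W^u(x_*)$. So the joint law has a density with respect to the product of this volume and $\upsilon^u$. This proves (II).

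\subsection{Annuli around arbitrary sets}

\begin{lem}\label{lem.volume}
There are $C,\rho_0>0$, depending only on $M$, such that $\vol(A_{\rho,r})\le Cr\rho^{-2D}$ for every $\Gamma$ and all $0<2r\le\rho\le\rho_0$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is closed. Fix a small $b>0$ and cover $M$ by $O(\rho^{-D})$ closed balls of radius $b\rho$. For two of these balls $B,B'$, let $S$ be the closed set of those $y\in B\cap A_{\rho,r}$ which have a nearest point of $\Gamma$ in $B'$. It suffices to show that $\vol(S)\lesssim r$.

If $S\ne\varnothing$, the distance between $B$ and $B'$ lies in $[\rho/4,2\rho]$. Use normal coordinates at the centre of $B$, and let $e$ be the unit vector pointing to the centre of $B'$. If $b$ and $\rho_0$ are small, then $\partial_e\dist(\cdot,p)\le-\frac12$ on $B$ for every $p\in B'$. Suppose that $y$ and $y+se$ lie in $S$, with $s>0$, and let $p\in B'$ be a point of $\Gamma$ nearest to $y$. Then
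$$
\rho-r\le\dist(y+se,p)\le\dist(y,p)-s/2\le\rho+r-s/2,
$$
so $s\le4r$. Thus every line parallel to $e$ meets $S$ in a set of length at most $4r$, and Fubini's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.srb}]
It remains to verify (III); the sharpness is shown in Sections~\ref{ex.log} and~\ref{ex.dim}. Fix $\eps>0$, and let $r=\delta(\eps/m)=Ce^{-\chi\eps/m}$ and $A=A_{\rho,r}$. By~\eqref{eq.log}, both $1/\rho$ and $1/m$ are $e^{o(1/m)}$.

(b) Let $\mathcal{E}$ be the set of $\rho$ such that $\mu(A_{\rho,r'})>r'\rho^{-2}$ for some $r'>0$. The Hardy--Littlewood maximal inequality, applied to the law of $\dist(\cdot,\Gamma)$ on the real line, gives $\Leb(\mathcal{E}\cap(0,s))\lesssim s^2$. For $\rho\notin\mathcal{E}$ we have $\mu(A)\le r\rho^{-2}=o(m)$.

(a) Choose $d$ with $D-1<d<\dim\mu$. There are sets $E$, of measure arbitrarily close to $1$, such that $\mu(E\cap B_s(y))\le C_Es^d$ for all $y\in M$ and $s>0$.

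The balls of radius $r/2$ around the points of a maximal $r$-separated subset of $A$ are disjoint and lie in $A_{\rho,2r}$. So by Lemma~\ref{lem.volume}, $A$ is covered by $O(r^{1-D}\rho^{-2D})$ balls of radius $r$. Let $\Lambda>1$ be a Lipschitz constant for $T^{-1}$. The preimage under $T^j$ of each of these balls lies in a ball of radius $\Lambda^jr$. Hence for $0<\eps'<1$
\begin{align*}
\mu\bigl(E\cap\{\tau_A\le\eps'/m\}\bigr)&\lesssim m^{-1}r^{1-D}\rho^{-2D}(\Lambda^{\eps'/m}r)^d\\
&=\exp\frac{\eps'd\log\Lambda-\chi\eps(d-D+1)+o(1)}{m}.
\end{align*}
This tends to $0$ if $\eps'$ is small, and the choice of $\eps'$ does not depend on $E$. Therefore $\mu(\tau_A\le\eps'/m)\to0$. Covering $[1,1/m]$ by boundedly many intervals of length $\lfloor\eps'/m\rfloor$, we obtain (III).
\end{proof}

The proof used the SRB property only to obtain (II) with an exponential $\delta$. Parts (a) and (b) therefore hold for every ergodic measure of a diffeomorphism which has such a product structure.

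\subsection{Annuli around typical points}
A sphere has thin annuli on those unstable discs that cross it transversally. The next lemma shows that, for a typical centre, near tangencies carry little mass.

\begin{lem}\label{lem.thin}
Let $s=6(D+1)/\alpha$. For almost every $z$, with $\Gamma=\{z\}$, we have $m(\rho)=O(\rho)$ and $\mu(A_{\rho,\rho^s})=o(m(\rho))$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $R$ be as in Section~\ref{sec.pesin}. Let $G\subset R$ be the set on which the conditional densities in (P5), in the coordinate $v$, are at most a given integer. Countably many such sets exhaust $\mu$, so it suffices to consider $z\in G$. The measure $\mu|_G$ is dominated by the image under $(\gamma,v)\mapsto\phi_\gamma(v)$ of a finite measure $\pi$, which is a constant multiple of $\upsilon^u\times\Leb_Q$. In particular $\mu(G\cap B_\rho(z))\lesssim\rho$, which gives $m(\rho)=O(\rho)$ at density points of $G$.

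Put
$$
F_z(\gamma,v)=\dist(\phi_\gamma(v),z)^2,\qquad F_z'=\partial F_z/\partial v_1.
$$
Fix $(\gamma,v)$ and let $z=\phi_{\bar\gamma}(\bar v)$ move along another unstable disc. The derivative of $F'_z(\gamma,v)$ with respect to $\bar v_1$ is the mixed Hessian of $\dist^2$, evaluated on the vectors $\partial_1\phi_\gamma(v)$ and $\partial_1\phi_{\bar\gamma}(\bar v)$. At $(x_*,x_*)$ this Hessian is $-2\langle\cdot,\cdot\rangle$, and both vectors are close to the first coordinate vector. By (P3) we may thus assume that the derivative is at most $-1$. Consequently
$$
\mu\{z\in G:|F_z'(\gamma,v)|\le\theta\}\lesssim\theta,
$$
uniformly in $(\gamma,v)$. By Fubini's theorem, $\sum_{i\ge0}2^{i/2}\pi(|F_z'|\le2^{-i})$ is an integrable function of $z\in G$. So for almost every $z\in G$ there is a constant $C_z$ with
\begin{equation}\label{eq.tangency}
\pi(|F_z'|\le\theta)\le C_z\theta^{1/2},\qquad0<\theta\le1.
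\end{equation}

Fix such a $z$, and let $r\le\rho\le1$. If $\phi_\gamma(v)\in A_{\rho,r}$, then $|F_z(\gamma,v)-\rho^2|\le3r$. The function $F_z'$ is uniformly $\alpha$-H\"older in $v$. Hence each segment of $Q$ parallel to the $v_1$-axis splits into $O(\theta^{-1/\alpha})$ intervals on which $F'_z$ oscillates by at most $\theta/2$. If one of these intervals contains a point where $|F_z'|>\theta$, then $F_z$ is monotone on it with $|F_z'|\ge\theta/2$. On that interval the set $\{|F_z-\rho^2|\le3r\}$ has length at most $12r/\theta$. The remaining intervals are accounted for by~\eqref{eq.tangency}. Taking $\theta=r^{\alpha/3}$, we obtain
$$
\mu(G\cap A_{\rho,r})\lesssim C_z\theta^{1/2}+r\theta^{-1-1/\alpha}\lesssim(C_z+1)r^{\alpha/6}.
$$

For $A=A_{\rho,\rho^s}$ this bound is $O(\rho^{D+1})$. That is $o(m)$, since $\liminf_{\rho\to0}m(\rho)/\rho^D>0$ for almost every $z$ by the differentiation theorem. Finally, $U\cup A$ is the closed ball of radius $\rho+\rho^s$. At a density point of $G$ we therefore have $\mu(A\setminus G)=o(m+\mu(A))$. Thus $\mu(A)=o(m)+o(\mu(A))$, which proves the lemma.
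\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.points}]
Since $\delta$ is exponential, Proposition~\ref{prop.points} applies with $d=1$ and any $\kappa>s$. By Lemma~\ref{lem.thin} we can take $\cS=(0,1)$. This proves the first statement. For the second, Lemma~\ref{lem.slope} gives
$$
\mu_U(\xi^t_U\le\ell)=1-\hat\alpha_{\ell+1}(t/m,U)\longrightarrow\Phi'_\ell(t),
$$
and for the Poisson process of intensity one $\Phi'_\ell(t)=\PP(X_t\le\ell-1)$.
\end{proof}

\section{Examples}\label{sec.examples}

\subsection{Expanding maps}
Let $\mu$ be ergodic, and let $\mathcal{A}$ be a countable partition whose $n$-cylinders $\zeta$ have diameter at most $\delta(n)$ and satisfy
$$
\mu(\zeta\cap T^{-n}E)\le C\mu(\zeta)\mu(E)
$$
for all Borel sets $E$. This inequality follows from bounded distortion and the big images condition of~\cite{HV}.

Take $R=\Omega$ and $\gamma^s(x)=x_0$, and let $\gamma^u(x)$ be the $\mathcal{A}$-itinerary of $x_{-1},x_{-2},\dots$. The inequality says that (II) holds with $h\le C$. Then (IV) and (V) hold as well. In the situation of Remark~\ref{rem.HV}, Theorem~\ref{thm.windows}(b) thus gives the conclusion of \cite[Theorem~1]{HV} from~\eqref{eq.exponents} and the existence of the limits~\eqref{eq.fixed}. The map need not be mixing.

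\medskip
In the remaining examples $T$ is a hyperbolic automorphism of $\mathbb{T}^2$, $\mu$ is Lebesgue measure, and $\Lambda>1$ is a Lipschitz constant for $T^{\pm1}$. We fix a recurrent, non-periodic point $z$ at which Theorem~\ref{thm.points} holds.

\subsection{The logarithmic condition is sharp}\label{ex.log}
Fix $b>0$. For a sequence $s_k\to0$ put
$$
Q_k=B_{s_k}(z),\quad L_k=\lfloor b/\mu(Q_k)\rfloor,\quad P_k=Q_k\cap\{\tau_{Q_k}>L_k\},\quad r_k=\Lambda^{-2L_k}.
$$
By Theorem~\ref{thm.points}, $\mu(P_k)\sim e^{-b}\mu(Q_k)$. Successive visits to $P_k$ are more than $L_k$ apart. So for fixed $t>0$ the variables $\xi^t_{P_k}$ are uniformly bounded, and their means tend to $t$. No limit of their laws can be compound Poisson. The same is true for any sets $U_k$ with
\begin{equation}\label{eq.close}
\mu(U_k\,\triangle\,P_k)=o(\mu(P_k)),
\end{equation}
because then $\mu(\xi^t_{U_k}\ne\xi^t_{P_k})\to0$.

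Let $F_k$ be a maximal $r_k$-separated subset of $P_k$. Then $P_k\subset B_{r_k}(F_k)$ and $|F_k|\lesssim\mu(Q_k)/r_k^2$. If $y\in B_{2r_k}(F_k)\setminus P_k$, then $T^jy$ is within $2\Lambda^jr_k$ of $\partial Q_k$ for some $0\le j\le L_k$. Hence
$$
\mu(B_{2r_k}(F_k)\setminus P_k)\lesssim(L_k+1)\Lambda^{-L_k}=o(\mu(P_k)).
$$
Write $N_k=|F_1|+\dots+|F_{k-1}|$. Choose the $s_k$ inductively so small that $s_k\le r_{k-1}$ and $N_kr_k^2\le\mu(Q_k)/k$, and let $\Gamma=\{z\}\cup\bigcup_kF_k$.

For any $\rho\in[r_k,2r_k]$, the set $U_k=B_\rho(\Gamma)$ satisfies~\eqref{eq.close}. Indeed, the earlier sets $F_i$ contribute $O(N_kr_k^2)$, and the neighbourhoods of the later ones lie in $B_{3r_k}(z)$. So the conclusion of Theorem~\ref{thm.main} fails along these intervals, which cannot be avoided by removing a set of radii of density zero.

On the other hand, for $r_k\le\rho<r_{k-1}$,
$$
m(\rho)\le\pi(s_k+\rho)^2+\pi N_k\rho^2\lesssim\mu(Q_k)+\rho^2+\mu(Q_{k-1})(\rho/r_{k-1})^2.
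$$
We have $\mu(Q_k)|\log r_k|\le2b\log\Lambda$, and $\rho^2|\log\rho|$ is increasing near $0$. It follows that $\limsup_{\rho\to0}m(\rho)|\log\rho|\le Cb$, with $C$ independent of $b$. Thus~\eqref{eq.log} cannot be weakened to $m(\rho)\le b'/|\log\rho|$ for any $b'>0$.

\subsection{The dimension condition is sharp}\label{ex.dim}
On $\mathbb{T}^2\times\mathbb{T}$, take the product of $T$ with a smooth circle diffeomorphism for which $0$ is a hyperbolic attracting fixed point. Lebesgue measure on $\mathbb{T}^2\times\{0\}$ is an ergodic hyperbolic SRB measure of dimension $2=D-1$. With $s_k,r_k,F_k$ as above, put
$$
\Gamma=\{(z,0)\}\cup\bigcup_k\bigl(F_k\times\{s_k^2\}\bigr),\qquad\rho_k=(s_k^4+r_k^2)^{1/2}.
$$
For $s_k^2<\rho\le s_{k-1}^2$, the trace of $B_\rho(\Gamma)$ on $\mathbb{T}^2\times\{0\}$ lies in $B_{s_k+\rho}(z)$. So $m(\rho)\lesssim\rho$, and~\eqref{eq.log} holds.

For $\rho=\rho_k$ with $k$ large, the trace contains $B_{r_k}(F_k)$ and is contained in $B_{r_k}(F_k)\cup B_{2\rho_k}(z)$. Since $\rho_k\sim s_k^2$, it satisfies~\eqref{eq.close}. Hence no limit along $(\rho_k)$ is compound Poisson, and the exceptional radii in Theorem~\ref{thm.srb}(b) do occur.

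\subsection{Windows of fixed length do not suffice}
We return to $\mathbb{T}^2$ and make a new inductive choice of integers $j_k\ge1$, radii $s_k$ and finite sets $F_k$. Write
$$
\rho_k=s_k^{3/2},\quad Q_k=B_{s_k}(z),\quad Q'_k=T^{j_k}Q_k,\quad N_k=|F_1|+\dots+|F_{k-1}|.
$$
Starting with a small $\rho_0$, first pick $j_k$ with $\dist(T^{j_k}z,z)<\rho_{k-1}/2$. Then pick $s_k$ so small that $Q_k$ and $Q_k'$ are disjoint subsets of $B_{\rho_{k-1}}(z)$ and
$$
\max(\Lambda^{j_k},N_k)\le s_k^{-1/4}.
$$
The $\rho_k$-neighbourhood of $Q_k\cup Q_k'$ has area $2\mu(Q_k)+O(s_k^{9/4})$. So there is a set $F_k\subset Q_k\cup Q'_k$ with $Q_k\cup Q'_k\subset B_{\rho_k}(F_k)$ and $|F_k|\lesssim1/s_k$. By moving its points slightly, we can arrange that all points of the compact set
$$
\Gamma=\{z\}\cup\bigcup_kF_k
$$
are non-periodic and lie on distinct orbits.

For $\rho_k\le\rho<\rho_{k-1}$, the set $B_\rho(\Gamma)$ is covered by $N_k\lesssim\rho^{-2/3}$ discs of radius $\rho$ and two discs of radius $s_k^{3/4}+\rho\le2\rho^{1/2}$. Hence $\rho^2\le m\lesssim\rho$, and $B_\rho(\Gamma)$ meets each local unstable leaf in a set of length $O(\rho^{1/3})$. Lemma~\ref{lem.volume} gives $\mu(A_{\rho,r})\lesssim r\rho^{-6}m$. Contraction and decay of correlations are exponential, and the distortion is bounded. So the hypotheses of \cite[Theorem~1]{HV} hold, with $d_0=\frac12$, $d_1=2$, $u_0=\frac13$, $\eta=1$ and $\beta=6$.

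For every $j\ge1$, the compact sets $\Gamma$ and $T^{-j}\Gamma$ are disjoint, so $U\cap T^{-j}U=\varnothing$ for small $\rho$. Thus $\hat\alpha_\ell=0$ for $\ell\ge2$ and $\alpha_1=\lambda_1=1$. The limit predicted by \cite[Theorem~1]{HV} is the Poisson law with mean $t$.

However, $B_{\rho_k}(\Gamma)$ differs from $Q_k\cup Q'_k$ by a set of measure $O(s_k^{9/4})=o(\mu(Q_k))$. An orbit visits $Q_k$ at time $n$ exactly when it visits $Q_k'$ at time $n+j_k$, and $j_k\mu(Q_k)\to0$. By Theorem~\ref{thm.points}, along $(\rho_k)$ the variable $\xi^t_U$ therefore converges to \emph{twice} a Poisson variable with mean $t/2$. This limit is compound Poisson, as Theorem~\ref{thm.srb} requires, but windows of fixed length do not detect its clusters.

The step of~\cite{HV} that fails here is in the estimate of $\mathcal{R}_2$, where the measure of $U$ on forward images of unstable leaves is replaced by $\mu(U)$. Assumption (V) supplies the bound needed for that step.

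\end{document}
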